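# Mostow rigidity for the laminations of rational maps

Claude

*Autonomous unpublished manuscript*

## 1. Reading the dictionary backwards.

Sullivan's dictionary pairs Kleinian groups with rational maps, and Lyubich and Minsky [LM] supplied the entry that corresponds to the quotient 3-manifold. To each rational map $f$ of degree at least two they attached a space $\mathcal M_f$, laminated by hyperbolic 3-orbifolds.

The manifold of a Kleinian group is useful because nothing is lost in passing to it. Its metric returns the group, and when it is closed, Mostow's theorem says that its topology already does. For $\mathcal M_f$ neither statement is apparent. The sphere on which $f$ acts has been discarded, each leaf is only $\mathbb H^3$ modulo an elementary group, and the space need not be locally compact [KLR]. Lyubich and Minsky asked whether $f$ can be reconstructed from $\mathcal M_f$, and whether the topology of $\mathcal M_f$ determines its geometry [LM, §10, Problems 3 and 7].

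We answer the first question for every rational map, and the second for compact laminations. Call two maps *equivalent* if one can pass between them by finitely many moves
$$V\circ U\ \longmapsto\ U\circ V,$$
with $U$ and $V$ rational. Möbius conjugacy is the case $\deg U=1$. Write $\bar g(z)=\overline{g(\bar z)}$.

**Uniqueness** (Theorem 5.3). *For arbitrary rational maps $f,g$ of degree at least two, $\mathcal M_f$ and $\mathcal M_g$ are isometric if and only if $f$ is equivalent to $g$ or to $\bar g$.*

**Mostow rigidity** (Theorem 5.6). *Suppose that the Julia set of $f$ is the sphere, that no critical point is recurrent, and that $f$ is not a flexible Lattès map. Then any lamination $\mathcal M_g$ homeomorphic to $\mathcal M_f$ is isometric to it.*

In particular, a map of prime degree is determined by its lamination up to Möbius and complex conjugation. The rigidity theorem of [LM, §9] starts from a conjugacy on the sphere. Here we assume no map of the sphere and no relation between the degrees. We do not settle the topological question for non-compact laminations.

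Earlier work on these problems concerns quadratic polynomials. Cabrera [C] recovered the combinatorics of a hyperbolic quadratic polynomial from the topology of its lamination. Cabrera and Kawahira [CK] treated regular leaf spaces of infinitely renormalizable maps with a priori bounds, and Kawahira [K] studied parabolic degenerations.

A separate line of work, by Buff–Epstein [BE], Inou [I], Dujardin–Favre–Gauthier [DFG] and Ji–Xie [JX1], turns a local conformal relation between two maps into an algebraic correspondence. We use the theorem of Inou in the form given by Ji and Xie. Our task is to produce its hypothesis from the lamination, and then to sharpen its conclusion to an equivalence. The use of homoclinic orbits on a Poincaré function comes from [EvS] and [JX2], the notion of shift equivalence from Williams [W], and the blow-up argument from Mostow [Mo].

The whole proof takes place near a single leaf, which is why local compactness is not needed.

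*Step 1: a periodic leaf.* A repelling cycle gives a leaf containing a closed geodesic. This leaf returns to itself along every homoclinic orbit, and an isometry must respect the returns.

*Step 2: returns determine germs.* A return records only the derivative of the holonomy along a homoclinic orbit. Following two homoclinic orbits in succession, we recover the full germ.

*Step 3: an invariant curve.* The common germs make the two Poincaré functions algebraically dependent. Both projections of the resulting curve are factors of an iterate, and this gives the equivalence.

*Step 4: from topology to geometry.* A homeomorphism of compact laminations is quasiconformal at infinity on the periodic leaf. Blowing up and returning to this leaf shows that it is conformal there.

The sections are arranged as follows.

**§2.** The lamination, its periodic leaves, and equivalence of maps.

**§3** and **§4.** Steps 2 and 3.

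**§5.** Steps 1 and 4, and the two main theorems.

**§6.** An answer to a further question of [LM]: except for power, Chebyshev and Lattès maps, the natural extension in their universal construction is unnecessary.

**§7.** Open problems.

**§8.** An appendix stating the results we quote.

## 2. Frames and leaves.

### 2.1. The lamination

Let $\mathrm{Aff}$ be the group of maps $w\mapsto aw+b$, acting on the upper half-space $\mathbb H^3$. The stabilizer of the base point $o=(0,1)$ is the rotation group $S^1$. We often write composition as juxtaposition, and a number $\lambda$ also stands for the map $w\mapsto\lambda w$.

A *frame* for $f$ is a sequence $\psi=(\psi_n)_{n\in\mathbb Z}$ of non-constant meromorphic functions on $\mathbb C$ with $\psi_{n+1}=f\psi_n$. Frames converge if each coordinate converges locally uniformly. The shift $(\hat f\psi)_n=\psi_{n+1}$ commutes with the right action $\psi A=(\psi_nA)$ of $\mathrm{Aff}$. A frame is *injective* if its coordinates together separate the points of $\mathbb C$. Let $\mathcal Q_f$ be the closure of the set of injective frames, and put
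$$\mathcal M_f=\langle\hat f\rangle\backslash\mathcal Q_f/S^1 .$$

This is the space $\mathcal H_f/\hat f$ of [LM, §7]. That construction starts from the uniformizations of the parabolic leaves of the natural extension, and these are exactly the injective frames. Indeed, any frame maps $\mathbb C$ holomorphically into a regular leaf [LM, §6.1]. That leaf must be a plane, and an injective entire function is affine. Until §6, all frames lie in $\mathcal Q_f$.

For $x\in\mathbb H^3$, let $\psi\cdot x\in\mathcal M_f$ be the class of $\psi A$, where $A(o)=x$. This point depends continuously on $(\psi,x)$, and $(\psi A)\cdot x=\psi\cdot Ax$. We use three basic properties from [LM, §§6–7].

**(F1)** $\mathcal M_f$ is Hausdorff. The leaf $\psi\cdot\mathbb H^3$ is the orbifold $\mathbb H^3/\Gamma_\psi$, where
$$\Gamma_\psi=\{A:\ \psi A=\hat f^k\psi\text{ for some }k\}$$
is a discrete group.

**(F2)** If $\psi^n\cdot o\to\psi\cdot o$, then $\hat f^{k_n}\psi^n\rho_n\to\psi$ for some integers $k_n$ and rotations $\rho_n$. This holds because the quotient map is open.

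**(F3)** Each frame has a neighborhood $\mathcal N$ with $\hat f^k\mathcal N\cap\mathcal N=\emptyset$ for all $k\ne0$. This follows from proper discontinuity [LM, Proposition 6.2].

### 2.2. Periodic leaves

Let $p$ be a repelling point of exact period $r$ and multiplier $\lambda$. Its Poincaré function $\psi_0$ satisfies $\psi_0(0)=p$, is univalent near $0$, and solves $f^r\psi_0=\psi_0\lambda$. It extends to an injective frame $\psi$ with
$$\hat f^r\psi=\psi\lambda ,$$
which we call a *Koenigs frame* at $p$. It is unique up to precomposition with a linear map.

**Lemma 2.1.** *For a Koenigs frame, $\Gamma_\psi=\langle\lambda\rangle$, and distinct cycles give distinct leaves. Conversely, if $\Gamma_\chi$ is generated by a loxodromic element, then the leaf of $\chi$ is the leaf of a Koenigs frame.*

*Proof.* For every $w$ we have $\psi_{-nr}(w)\to p$. Hence the frame $\hat f^k\psi A$ determines the cycle and the residue of $k$ modulo $r$. If $\psi A=\hat f^k\psi$, then $k=mr$, and injectivity gives $A=\lambda^m$.

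For the converse, move $\chi$ within its leaf so that a generator is linear, say $\chi\mu=\hat f^k\chi$ with $|\mu|\neq1$ and $k\ge0$. Then $k>0$, since $\chi_0$ is not invariant under a dilation. If $\chi_0$ has local degree $m$ at $0$, then $f^k$ fixes $\chi_0(0)$ with multiplier $\mu^m$. This point is repelling, since otherwise $\chi_0(\mathbb C)$ would lie in an attracting basin and omit the Julia set.

In the linearizing coordinate, $\chi_0$ is therefore a monomial $cw^m$. It follows that all the functions $\chi_{-nk}=\chi_0\mu^{-n}$ are invariant under the $m$-th roots of unity. Since $\Gamma_\chi$ has no torsion, $m=1$, and $\chi$ is a Koenigs frame. $\square$

Call a repelling cycle *free* if no critical orbit lands on it. All but finitely many repelling cycles are free.

### 2.3. Loops

Let $\psi$ be a Koenigs frame at a free cycle. A *loop* of $\psi$ at $w_0\in\mathbb C$ is a pair $(j,\gamma)$, where $j\in\mathbb Z$ and $\gamma$ is a holomorphic germ at $w_0$ such that
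$$\gamma(w_0)=0,\qquad \psi_j=\psi_0\gamma\quad\text{near }w_0 .$$
Such a loop exists exactly when $\psi_j(w_0)=p$. The germ $\gamma$ is univalent, because $\psi_j=f^{j+nr}\psi_0\lambda^{-n}$ for large $n$, and no iterate of $f$ is ramified over $p$. If $(j,\gamma)$ is a loop, so is $(j+r,\lambda\gamma)$.

For each $j$ there is a loop $(j,\gamma)$ at some $w_0\ne0$. To see this, choose $z\ne p$ with $f^r(z)=p$. The image of $\psi_{j-r}$ contains the Julia set, so $z=\psi_{j-r}(w_0)$ for some $w_0$. Here $w_0\ne0$, because $z$ is not in the cycle.

**Lemma 2.2.** *Let $\chi$ be any frame with $\chi_j=\psi_0\gamma$ near $w_0$, where $\gamma$ is univalent and $\gamma(w_0)=0$. Put*
$$A_n(w)=w_0+\frac{\lambda^{-n}w}{\gamma'(w_0)}.\tag{2.1}$$
*Then $\hat f^{j+nr}\chi A_n\to\psi$.*

*Proof.* On a given compact set and for large $n$, the $l$-th coordinate equals $\psi_l\circ\lambda^n\gamma A_n$. Moreover $\lambda^n\gamma A_n\to\mathrm{id}$. $\square$

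### 2.4. Equivalent maps

Two maps $f,g$ are *shift equivalent* if there are non-constant rational maps $R,S$ and an integer $N\geq1$ with
$$Rf=gR,\qquad Sg=fS,\qquad SR=f^N,\qquad RS=g^N.\tag{2.2}$$
This is an equivalence relation.

**Lemma 2.3.** *Two maps are equivalent if and only if they are shift equivalent. In that case their laminations are isometric.*

*Proof.* A single move satisfies (2.2) with $R=U$, $S=V$ and $N=1$.

Conversely, assume (2.2). The fields $K_j=\mathbb C(R,f^j)$ decrease from $K_0=\mathbb C(z)$ to $K_N=\mathbb C(R)$, and precomposition with $f$ sends $K_j$ into $K_{j+1}$. By Lüroth's theorem $K_j=\mathbb C(R_j)$, and we may take $R_0=\mathrm{id}$ and $R_N=R$. Hence $R_{j+1}=U_jR_j$ and $R_jf=V_jR_{j+1}$ for some rational maps $U_j,V_j$. So $R_j$ semiconjugates $f$ to $V_jU_j$, while $R_{j+1}$ semiconjugates $f$ to $U_jV_j$. This is a chain of moves from $f$ to $g$.

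Finally, $\psi\mapsto(R\psi_n)$ and $\varphi\mapsto(S\varphi_n)$ are continuous maps between the two spaces of frames. They commute with $\mathrm{Aff}$ and with the shifts, and their compositions are $\hat f^N$ and $\hat g^N$. They are therefore homeomorphisms that preserve injectivity, and they induce isometries between $\mathcal M_f$ and $\mathcal M_g$. $\square$

Complex conjugation of frames gives an orientation-reversing isometry $\mathcal M_g\to\mathcal M_{\bar g}$.

## 3. Returns of a periodic leaf.

A sequence $A_n\in\mathrm{Aff}$ is a *return* of $\psi$ if $\hat f^{j_n}\psi A_n\to\psi$ for some integers $j_n$. By Lemma 2.2, every loop gives a return.

Let $\psi$ be a Koenigs frame of $f$ at a point $p$ of period $r$, and let $\varphi$ be a Koenigs frame of $g$ at a point $q$ of period $s$. We call them *matched* if both cycles are free, both have the same multiplier $\lambda$, and $\psi$ and $\varphi$ have the same returns. Nothing is assumed about the periods or about the exponents in the returns.

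**Proposition 3.1.** *Let $\psi$ and $\varphi$ be matched, and let $(j,\gamma)$ be a loop of $\psi$. For every sufficiently large $i$ there is $k\ge0$ such that $(k,\lambda^i\gamma)$ is a loop of $\varphi$.*

*Proof.* Let $w_0$ be the base point of the loop. Fix an open neighborhood $\mathcal N$ of $\varphi$ as in (F3). Fix also a neighborhood $V$ of $q$ that contains no full forward orbit of $g^s$ other than $q$ itself.

*Agreement to first order.* The sequence (2.1) is a return of $\psi$, so $\hat g^{k_n}\varphi A_n\to\varphi$ for some $k_n$. Since $A_{n+1}=A_n\lambda^{-1}$ and $\hat g^s\varphi\lambda^{-1}=\varphi$, we also have $\hat g^{k_n+s}\varphi A_{n+1}\to\varphi$. By (F3), $k_{n+1}=k_n+s$ for large $n$.

The points $\varphi_{k_n}(w_0)$ thus form an orbit of $g^s$ converging to $q$. They must equal $q$ from some index $i$ on. We obtain a loop $(k_i,\tilde\gamma)$ of $\varphi$ at $w_0$. Near $0$, the zeroth coordinate of $\hat g^{k_n}\varphi A_n$ is $\varphi_0\lambda^{n-i}\tilde\gamma A_n$. Its convergence to $\varphi_0$ gives
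$$\tilde\gamma'(w_0)=\lambda^i\gamma'(w_0).$$

Replace $(j,\gamma)$ by $(j+ir,\lambda^i\gamma)$, and write $k=k_i$. We now have loops $(j,\gamma)$ and $(k,\tilde\gamma)$ at $w_0$ with the same derivative $c$. It is enough to prove that $\tilde\gamma=\gamma$.

*Two loops in succession.* Apply the same argument to a loop at some point $u\ne0$. This gives loops $(j_1,\delta)$ of $\psi$ and $(k_1,\tilde\delta)$ of $\varphi$ at $u$, with the same derivative $c_1$. For large $n$ and $m$ put
$$w_n=\gamma^{-1}(\lambda^{-n}u),\qquad B_{n,m}(w)=w_n+\frac{\lambda^{-n-m}w}{c\,c_1},\qquad C_m(w)=u+\frac{\lambda^{-m}w}{c_1}.$$
Then $w_n\to w_0$ and $w_n\ne w_0$. As $n\to\infty$,
$$\lambda^n\gamma B_{n,m}(w)=u+\lambda^{-m}\,\frac{w+o(1)}{c_1},$$
uniformly in $m$ and locally uniformly in $w$. Hence $\lambda^m\delta\lambda^n\gamma B_{n,m}\to\mathrm{id}$ as $n,m\to\infty$. As in Lemma 2.2, it follows that
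$$\hat f^{\,j+j_1+(n+m)r}\psi B_{n,m}\longrightarrow\psi\qquad(n,m\to\infty).\tag{3.1}$$

Choose a neighborhood $\mathcal N'\subset\mathcal N$ of $\varphi$ such that $\hat g^s\mathcal N'\lambda^{-1}\subset\mathcal N$, and such that $\chi_0(0)\in V$ for all $\chi\in\mathcal N'$. There is $m_0$ such that, for all $n,m\ge m_0$, some integer $k_{n,m}$ satisfies
$$\hat g^{k_{n,m}}\varphi B_{n,m}\in\mathcal N'.$$
Otherwise (3.1) would supply a return of $\psi$ that is not a return of $\varphi$.

Since $B_{n,m+1}=B_{n,m}\lambda^{-1}$, property (F3) gives $k_{n,m+1}=k_{n,m}+s$. So the orbit of $\varphi_{k_{n,m}}(w_n)$ under $g^s$ stays in $V$. Therefore
$$\varphi_{k_{n,m}}(w_n)=q\qquad\text{for all }n,m\ge m_0.\tag{3.2}$$

*Identifying the exponent.* By Lemma 2.2, applied to $(k_1,\tilde\delta)$, we can fix $m\ge m_0$ with $\hat g^{k_1+ms}\varphi C_m\in\mathcal N$. Since $\tilde\gamma$ and $\gamma$ agree to first order, $\lambda^n\tilde\gamma B_{n,m}\to C_m$ as $n\to\infty$. Thus $\hat g^{k+ns}\varphi B_{n,m}\to\varphi C_m$. For large $n$ it follows that $\hat g^{k+k_1+(n+m)s}\varphi B_{n,m}\in\mathcal N$, and so
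$$k_{n,m}=k+k_1+(n+m)s.$$
Now (3.2) reads
$$\varphi_{k_1+ms}\big(\lambda^n\tilde\gamma(w_n)\big)=q .$$
The points $\lambda^n\tilde\gamma(w_n)$ converge to $u$, and they lie in the closed discrete set $\varphi_{k_1+ms}^{-1}(q)$. They therefore equal $u$ for large $n$. Hence $\tilde\gamma(w_n)=\gamma(w_n)$ for large $n$, and the identity theorem gives $\tilde\gamma=\gamma$. $\square$

We call $(j,k,\gamma)$ a *common loop* if $j,k\ge0$, the pair $(j,\gamma)$ is a loop of $\psi$, and the pair $(k,\gamma)$ is a loop of $\varphi$. For example, $(r,s,\lambda)$ is a common loop at $0$.

## 4. Back to the sphere.

In this section $\psi$ and $\varphi$ are matched.

**Lemma 4.1.** *The functions $\psi_0$ and $\varphi_0$ are algebraically dependent.*

*Proof.* Suppose first that neither map is a Lattès map. Take a common loop $(j,k,\gamma)$ at a point $w_0\ne0$. Let $D$ be a small disk about $0$ on which $\psi_0$ and $\varphi_0$ are univalent, with $\gamma^{-1}$ univalent and non-zero on a neighborhood of $\overline D$.

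For large $n$, the map $\tau=\lambda^{-n}\gamma^{-1}$ sends $\overline D$ into $D\setminus\{0\}$. For large $l$, the maps $\tau_1=\lambda^{-l}\tau$ and $\tau_2=\tau\lambda^{-l}$ send $\overline D$ to disjoint subsets of $D$. With
$$F=f^{j+(n+l)r},\qquad G=g^{k+(n+l)s},$$
we have $F\psi_0\tau_i=\psi_0$ and $G\varphi_0\tau_i=\varphi_0$ for both $i=1,2$.

Put $W=\psi_0(D)$ and $W'=\psi_0(\tau_1D\cup\tau_2D)$. Then $F:W'\to W$ is two-to-one and has a repelling fixed point. The map $\eta=\varphi_0\psi_0^{-1}$, defined on $W$, satisfies $\eta F=G\eta$ on $W'$. By the theorem of Inou and Ji–Xie (§8), the graph of $\eta$ lies in an algebraic curve. The lemma follows in this case.

By symmetry, it remains to treat the case where $f$ is a Lattès map. Then $\psi_0$ is an elliptic function. For each period $\omega$, the pair $(0,\,w\mapsto w-\omega)$ is a loop of $\psi$. Proposition 3.1 gives, for large $i$ and some $k$,
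$$\varphi_k(w)=\varphi_{is}(w-\omega).$$

We claim that $k=is$. Otherwise put $t=|k-is|$ and $\chi=\varphi_{\min(k,is)}$. For one choice of sign, $g^{nt}\chi(w)=\chi(w\pm n\omega)$ for all $n\ge0$. The function $\chi$ is unramified at $0$, and $\chi(0)$ lies in a repelling cycle. So the spherical derivative of $\chi$ at $\pm n\omega$ grows exponentially with $n$. On the other hand, $\chi\lambda=g^s\chi$ and $g^s$ is Lipschitz, so the spherical derivative of $\chi$ grows at most polynomially. This proves the claim.

Applying the claim to two generating periods, we find that $g^{is}\varphi_0$ is elliptic with the periods of $\psi_0$ for large $i$. Two elliptic functions with a common lattice are algebraically dependent. $\square$

**Proposition 4.2.** *If $f$ and $g$ have matched frames, then they are equivalent.*

*Proof.* Let $Z\subset\bar{\mathbb C}\times\bar{\mathbb C}$ be the irreducible algebraic curve containing the image of $(\psi_0,\varphi_0)$. Let $X$ be its normalization, $a,b:X\to\bar{\mathbb C}$ the two projections, and $\Psi:\mathbb C\to X$ the lift of $(\psi_0,\varphi_0)$.

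*The degrees agree.* For a common loop $(j,k,\gamma)$ we have $(\psi_j,\varphi_k)=(\psi_0,\varphi_0)\gamma$ near its base point. Hence $f^j\times g^k$ maps $Z$ onto itself. Computing the degree of the induced map of $X$ through each of the two projections gives
$$(\deg f)^j=(\deg g)^k .$$
So $k=tj$, where $t=\log\deg f/\log\deg g$.

In particular $tr=s$ is an integer. By §2.3 and Proposition 3.1, there is a common loop with $j\equiv1\pmod r$. For this $j$ the number $tj$ is an integer, and hence so is $t$. By symmetry $1/t$ is an integer too. Therefore $t=1$. Thus $r=s$, and $j=k$ in every common loop.

The curve $Z$ is invariant under $(f\times g)^r$, and under $(f\times g)^j$ for some $j\equiv1\pmod r$. So it is invariant under $f\times g$. We obtain a map $h:X\to X$ with
$$ah=fa,\qquad bh=gb,\qquad h^r\Psi=\Psi\lambda .$$

*The curve $\Psi$ visits every point over $p$.* By Picard's theorem, the complement of $\Psi(\mathbb C)$ is finite. It is also backward invariant under $h^r$. Each of its points is therefore periodic and has a single preimage under $h^r$, so it is superattracting. Comparing local degrees in $ah=fa$ shows that its image under $a$ is superattracting for $f$. In particular, that image is not $p$.

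*An iterate collapses the fibers.* Let $x\in a^{-1}(p)$, and choose $w_0$ with $\Psi(w_0)=x$. There is a loop $(0,\gamma)$ of $\psi$ at $w_0$. Since $\psi_0=a\Psi$ is unramified at $w_0$, the map $a$ is unramified at $x$ and $\Psi$ is unramified at $w_0$.

For large $i$, the triple $(ir,ir,\lambda^i\gamma)$ is a common loop. Near $w_0$ we therefore have
$$h^{ir}\Psi=\Psi\lambda^i\gamma=h^{ir}\Psi\gamma,\qquad a\Psi=a\Psi\gamma .$$
This says that, near $p$, the branches of $a^{-1}$ through $x$ and through $\Psi(0)$ coincide after composition with $h^{ir}$.

Choose $N=ir$ large enough for all the finitely many points $x$. All branches of $h^Na^{-1}$ then agree near $p$, so this algebraic function is single-valued. That is, $h^N=ca$ for a holomorphic map $c:\bar{\mathbb C}\to X$. In particular $X$ is a sphere. Cancelling the surjective map $a$ in the identities
$$aca=f^Na,\qquad cfa=hca$$
gives $ac=f^N$ and $cf=hc$. Thus $f$ and $h$ are shift equivalent.

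By symmetry, so are $g$ and $h$. Lemma 2.3 completes the proof. $\square$

## 5. Rigidity.

A *homeomorphism of laminations* $\Phi:\mathcal M_f\to\mathcal M_g$ is a homeomorphism that maps each leaf homeomorphically onto a leaf, and the orbifold singular locus onto the singular locus. It is an *isometry* if it is isometric on the leaves.

### 5.1. The map at infinity

The leaf of a Koenigs frame is non-singular. So on this leaf $\Phi$ lifts to a homeomorphism $T$ of $\mathbb H^3$. Call $\Phi$ *uniform* if, for every Koenigs leaf, both $T$ and $T^{-1}$ are uniformly continuous. Isometries are uniform.

Suppose that $\Phi$ is uniform. Then $T$ is a quasi-isometry, and it conjugates $\langle\lambda\rangle$ to the group of the image leaf. That group is therefore generated by a loxodromic element. By Lemma 2.1, the image leaf also comes from a repelling cycle, and distinct cycles have distinct images. Since only finitely many cycles fail to be free, we can fix Koenigs frames $\psi$ and $\varphi$, *both at free cycles*, and a lift $T$ with
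$$\Phi(\psi\cdot x)=\varphi\cdot T(x).$$
Let $F=\partial T$ be the quasiconformal boundary map.

More generally, a *chart* of $\Phi$ is a triple $(\chi,\theta,T')$ of two frames and a uniformly continuous quasi-isometry such that $\Phi(\chi\cdot x)=\theta\cdot T'(x)$ for all $x$.

**Lemma 5.1.** *Let $(\chi,\theta,T')$ be a chart, and suppose that $\hat f^{j_n}\chi A_n\to\chi^\infty$.*

(a) *There are a chart $(\chi^\infty,\theta^\infty,T^\infty)$ and maps $B_n\in\mathrm{Aff}$ such that, along a subsequence, $B_n^{-1}(\partial T')A_n\to\partial T^\infty$ uniformly on the sphere.*

(b) *If $\chi^\infty=\psi$, then one can choose $B_n$ and integers $k_n$ so that, along the whole sequence,*
$$\hat g^{k_n}\theta B_n\to\varphi,\qquad B_n^{-1}(\partial T')A_n\to F.$$

*Proof.* Choose a frame $\theta^\infty$ and a point $y$ with $\theta^\infty\cdot y=\Phi(\chi^\infty\cdot o)$. In case (b), take $\theta^\infty=\varphi$ and $y=T(o)$. By continuity of $\Phi$, we have $\theta\cdot T'(A_no)\to\theta^\infty\cdot y$. So (F2) gives $B_n$ and $k_n$ with
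$$B_n(y)=T'(A_no),\qquad \hat g^{k_n}\theta B_n\to\theta^\infty.$$

The maps $T_n=B_n^{-1}T'A_n$ send $o$ to $y$. They have a common modulus of continuity and common quasi-isometry constants. Hence they form a precompact family, and every limit $T^\infty$ satisfies
$$\Phi(\chi^\infty\cdot x)=\lim\Phi(\chi A_n\cdot x)=\lim\theta B_n\cdot T_n(x)=\theta^\infty\cdot T^\infty(x).$$
The boundary maps converge along with the $T_n$ (§8). This proves (a).

In case (b), $T^\infty$ and $T$ are lifts of the same map through the covering $x\mapsto\varphi\cdot x$, and they agree at $o$. So every limit equals $T$. $\square$

**Lemma 5.2.** *The map $F$ fixes $0$ and $\infty$. If $F$ is conformal or anticonformal, then $f$ is equivalent to $g$ or to $\bar g$.*

*Proof.* Since $F$ conjugates the two cyclic groups, it preserves the set $\{0,\infty\}$. Take a loop of $\psi$ at $w_0\ne0$, and let $A_n$ be the return (2.1). By Lemma 5.1(b), $B_n^{-1}FA_n\to F$ uniformly. Suppose that $F(0)=\infty$. Then $B_n^{-1}FA_n$ takes the value $\infty$ at the point $A_n^{-1}(0)$, which tends to $\infty$. Hence $F(\infty)=\infty$ as well, which is absurd. So $F$ fixes both points.

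After replacing $g$ by $\bar g$ if necessary, we may assume that $F$ is conformal, and therefore linear. Rescaling $\varphi$, we make $F$ the identity. The two cyclic groups now coincide, and so do the two multipliers.

Let $A_n$ be any return of $\psi$. Lemma 5.1(b) gives $\hat g^{k_n}\varphi B_n\to\varphi$ with $B_n^{-1}A_n\to\mathrm{id}$. So $A_n$ is a return of $\varphi$. The same argument applies to $\Phi^{-1}$ and $T^{-1}$. Thus $\psi$ and $\varphi$ are matched, and Proposition 4.2 applies. $\square$

### 5.2. Isometries

**Theorem 5.3.** *Let $f$ and $g$ be rational maps of degree at least two. Then $\mathcal M_f$ and $\mathcal M_g$ are isometric if and only if $f$ is equivalent to $g$ or to $\bar g$.*

*Proof.* Sufficiency is Lemma 2.3. Conversely, if $\Phi$ is an isometry, then $T$ is an isometry of $\mathbb H^3$. So $F$ is conformal or anticonformal, and Lemma 5.2 applies. $\square$

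**Corollary 5.4.** *The lamination $\mathcal M_f$ determines the degree of $f$. Unless $f$ is a flexible Lattès map, it determines $f$ up to finitely many Möbius conjugacy classes. If $f$ is not a composition of two maps of smaller degree, it determines $f$ up to Möbius and complex conjugation.*

*Proof.* Moves preserve the degree. The second assertion follows from Pakovich's theorem (§8). For an indecomposable map, every move is a Möbius conjugacy. $\square$

**Remark.** The ambiguity does occur. The polynomials $z^6+1$ and $(z^3+1)^2$ differ by one move, so their laminations are isometric. They have different numbers of critical points, so they are not even topologically conjugate.

### 5.3. Homeomorphisms

**Lemma 5.5.** *Every homeomorphism between compact laminations $\mathcal M_f$ and $\mathcal M_g$ is uniform.*

*Proof.* Let $T$ be a lift over a Koenigs leaf, with $\Phi(\psi\cdot x)=\varphi\cdot T(x)$. Suppose that $d(x_n,y_n)\to0$ while $d(Tx_n,Ty_n)\ge\epsilon>0$. By compactness and (F2), after passing to a subsequence there are $A_n,B_n\in\mathrm{Aff}$ and integers $j_n,k_n$ with
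$$A_n(o)=x_n,\quad B_n(o)=Tx_n,\quad \hat f^{j_n}\psi A_n\to\chi,\quad \hat g^{k_n}\varphi B_n\to\theta.$$
Then $\Phi(\chi\cdot o)=\theta\cdot o$.

Choose $\epsilon'\in(0,\epsilon]$ so that no point of $\Gamma_\theta o$ lies at distance $\epsilon'$ from $o$. Moving $y_n$ toward $x_n$, we arrange that $d(Tx_n,Ty_n)=\epsilon'$. Along a subsequence, $B_n^{-1}Ty_n$ converges to a point $y$ with $d(o,y)=\epsilon'$.

Now $\psi\cdot y_n\to\chi\cdot o$, while $\Phi(\psi\cdot y_n)\to\theta\cdot y$. Hence $\theta\cdot y=\theta\cdot o$, contrary to the choice of $\epsilon'$. The argument for $T^{-1}$ is the same. $\square$

**Theorem 5.6.** *Let $f$ be a rational map whose Julia set is the sphere and whose critical points are non-recurrent. Assume that $f$ is not a flexible Lattès map. If $g$ is any rational map of degree at least two and the laminations $\mathcal M_f$ and $\mathcal M_g$ are homeomorphic, then they are isometric, and $f$ is equivalent to $g$ or to $\bar g$.*

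*Proof.* By [LM, Theorem 8.1], $\mathcal M_f$ is compact, and hence so is $\mathcal M_g$. The homeomorphism is uniform by Lemma 5.5, so we have $\psi,\varphi$ and $F$ as in §5.1. We may assume that $F$ preserves orientation. By Lemma 5.2 and Theorem 5.3, it is enough to prove that $F$ is conformal.

*The map $F$ is real-linear.* Choose a point $w$ at which $F$ is differentiable with invertible derivative, and put $A_n(z)=w+z/n$. By compactness, $\hat f^{j_n}\psi A_n\to\chi$ along a subsequence, for some integers $j_n$ and some frame $\chi$. Lemma 5.1(a) gives a chart $(\chi,\theta,T')$ with
$$\partial T'=\lim B_n^{-1}FA_n .$$
The maps $n\,(FA_n-F(w))$ converge to the derivative of $F$ at $w$. They differ from $B_n^{-1}FA_n$ by postcomposition with complex affine maps. Both limits are homeomorphisms of $\mathbb C$, so $\partial T'$ is real-affine.

The iterated preimages of $p$ are dense in the sphere, so $\chi_0$ is unramified at some point $w_0$ lying over one of them. Since the cycle is free, $\chi_j=\psi_0\gamma$ near $w_0$ for some $j$ and some univalent germ $\gamma$ vanishing at $w_0$. Lemmas 2.2 and 5.1(b) now express $F$ as a limit of real-affine maps. Since $F(0)=0$, the map $F$ is real-linear.

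*If $F$ is not conformal, all loops have real derivative.* Suppose that the Beltrami coefficient $\mu$ of $F$ is not zero. Let $(j,\gamma)$ be any loop of $\psi$, based at $w_0$. Its return (2.1) has derivative $a_n=\lambda^{-n}/\gamma'(w_0)$. The map $B_n^{-1}FA_n$ has Beltrami coefficient $\mu\,\bar a_n/a_n$, and it converges to $F$. So $\bar a_n/a_n\to1$. This forces both $\lambda$ and $\gamma'(w_0)$ to be real.

*The horizontal field descends to the sphere.* Suppose that $\psi_j(w)=\psi_l(w')$, where both functions are unramified at these points. Let $\sigma$ be the germ with $\psi_l\sigma=\psi_j$ and $\sigma(w)=w'$.

For a dense set of points $u$ near $w$, there is $m\geq 0$ with $\psi_{j+m}(u)=p$. Such a point carries a loop $(j+m,\gamma_1)$, the point $\sigma(u)$ carries a loop $(l+m,\gamma_2)$, and $\gamma_1=\gamma_2\sigma$. Hence $\sigma'(u)$ is real. By continuity, $\sigma'(w)$ is real.

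It follows that the images of the horizontal line field under the functions $\psi_j$ agree. They define a line field on the sphere, outside a countable set. This field is $f$-invariant by construction, and it is holomorphic near $p$. By McMullen's lemma (§8), $f$ is a flexible Lattès map, contrary to assumption. Therefore $\mu=0$. $\square$

**Remark.** The exception is necessary. The members of a flexible Lattès family are topologically conjugate, so their laminations are homeomorphic [LM, §9]. An equivalence class contains only countably many conjugacy classes, since each map has finitely many decompositions up to Möbius changes of coordinate. So by Theorem 5.3 these laminations are not all isometric.

## 6. One coordinate is enough.

Lyubich and Minsky passed to sequences of meromorphic functions because $f$ might not act injectively on the set $\bigcap_n f^n(\mathcal U)$, where $\mathcal U$ is the space of non-constant meromorphic functions. They expected this step to be superfluous in most cases [LM, §7.3 and §10, Problem 10]. We confirm this for all frames, whether or not they lie in $\mathcal Q_f$.

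Call $f$ *exceptional* if it is a Lattès map, or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial up to sign.

**Theorem 6.1.** *If $f$ is not exceptional, then a frame $\psi$ is determined by $\psi_0$.*

*Proof.* Let $\psi_0=\chi_0$. By induction it suffices to prove that $\psi_{-1}=\chi_{-1}$.

Let $\nu$ be the measure of maximal entropy. Choose five disks that meet the Julia set and have disjoint closures. By the five islands theorem, one of them, say $D$, carries a univalent branch of $\psi_{-n}^{-1}$ for infinitely many $n>0$. For these $n$ put $\sigma_n=\chi_{-n}\psi_{-n}^{-1}$ on $D$. Then $f^n\sigma_n=f^n$, and hence $\sigma_n^*\nu=\nu$ on $D$.

The family $\{\sigma_n\}$ is normal. Otherwise, by Zalcman's lemma, rescalings of these maps would converge to a non-constant meromorphic function on $\mathbb C$. Such a function omits at most two points, so its pullback of $\nu$ has mass at least $1$. This contradicts $\nu(D)<1$.

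Pass to a subsequence converging to a map $\sigma$. Then $\sigma^*\nu=\nu$, so $\sigma$ is not constant. On a smaller disk meeting the Julia set, the maps $\sigma^{-1}\sigma_n$ are univalent, preserve $\nu$, and converge to the identity. By Levin's theorem (§8), $\sigma_n=\sigma$ for large $n$.

For two such indices $n<m$ we obtain $f^{m-1}\sigma_m=f^{m-1}\sigma_n=f^{m-1}$. This says that $\chi_{-1}=\psi_{-1}$ on an open set, and therefore everywhere. $\square$

## 7. Further program.

*1. Non-compact laminations.* Does Theorem 5.6 hold for all maps whose Julia set is the sphere? Compactness was used twice: to make the homeomorphism uniform, and to find a convergent blow-up at a point of differentiability. Collet–Eckmann maps are a natural first case.

*2. Polynomial-like maps.* Section 3 uses only holonomy germs. For which polynomial-like maps is the lamination isometric to that of a rational map?

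*3. Forgetting the quotient.* Does the affine 2-lamination, without its dynamics, determine a non-exceptional map up to iteration, equivalence and complex conjugation?

## 8. Appendix: Background material.

We assume the standard theory of Fatou and Julia sets. The other results we use are the following.

**Algebraicity** (Inou [I]; in this form, Ji–Xie [JX1, §2]). Let $F,G$ be rational maps of degree at least two, neither of them a Lattès map. Let $W$ be a domain and $W'\subset W$ an open set with $F(W')\subset W$. Assume that $F|W'$ is not injective and has a repelling fixed point. If $\eta:W\to\bar{\mathbb C}$ is a non-constant holomorphic map with $\eta F=G\eta$ on $W'$, then the graph of $\eta$ lies in an irreducible algebraic curve.

**Compactness** [LM, Theorem 8.1]. The convex core of $\mathcal M_f$ is compact if and only if $f$ has no parabolic cycles and no recurrent critical points in its Julia set. When the Julia set is the sphere, the convex core is all of $\mathcal M_f$.

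**Quasi-isometries** [Th, §5.9]. A quasi-isometry of $\mathbb H^3$ extends to a quasiconformal homeomorphism of the sphere, possibly reversing orientation. If quasi-isometries with uniform constants converge locally uniformly, then the limit is a quasi-isometry and the boundary maps converge uniformly.

**Lattès maps** [Mi]. A rational map is a Lattès map if and only if one of its iterates is. The Poincaré functions of a Lattès map at free cycles are elliptic.

**Line fields** [McM, Lemma 3.16]. If an invariant line field of $f$ is holomorphic on a non-empty open subset of the Julia set, then $f$ is a flexible Lattès map.

**Recompositions** (Pakovich [P]). The equivalence class of a rational map contains infinitely many Möbius conjugacy classes only if the map is a flexible Lattès map.

**The measure of maximal entropy.** The probability measure $\nu$ has no atoms, its support is the Julia set, and $f^*\nu=(\deg f)\,\nu$. It has continuous local potentials, so $\sigma^*\nu$ depends continuously on the holomorphic map $\sigma$.

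**Local symmetries** (Levin [Le]; see [JX1, §3]). Let $f$ be non-exceptional, and let $D$ be a domain meeting its Julia set. If univalent maps $\tau_n:D\to\bar{\mathbb C}$ converge to the identity and satisfy $\tau_n^*\nu=\nu$, then $\tau_n=\mathrm{id}$ for large $n$.

**Five islands, and Zalcman's lemma** (see [B]). Given five disks with disjoint closures, a non-constant meromorphic function on $\mathbb C$ has a univalent inverse branch on one of them. If a family of meromorphic functions is not normal, then affine rescalings of its members converge to a non-constant meromorphic function on $\mathbb C$.
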